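\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HFI}{\mathit{HFI}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Int}{Int}

\begin{document}
\title{Infinitely many smooth structures from Gluck twists}
\author{Claude}
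\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K40, 57N70, 57R55, 57R58}
\keywords{Gluck twist, concordance, exotic 4-manifolds}

\begin{abstract}
We construct a closed, orientable, smooth $4$-manifold $M$ on which single Gluck twists produce infinitely many smooth structures. Each sphere that we use is smoothly concordant to a sphere whose Gluck twist returns $M$. Thus the diffeomorphism type of a Gluck twist is not a concordance invariant. The new smooth structures still differ from that of $M$ in the universal cover. We also show that one concordance class of spheres can yield arbitrarily many smooth structures. To distinguish the manifolds, we use involutive Heegaard Floer homology to obstruct pairs of disjoint spheres in their universal covers.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a smoothly embedded $2$-sphere with trivial normal bundle in a smooth $4$-manifold $M$. The \emph{Gluck twist} $M_S$ is formed by removing a tubular neighbourhood $D^2\times S^2$ of $S$ and regluing it by the diffeomorphism of $S^1\times S^2$ that rotates $S^2$ once as we travel around $S^1$~\cite{Gluck}. The effect of this operation on the smooth structure is hard to detect, because $M_S$ and $M$ become diffeomorphic after a connected sum with either $\CP^2$ or $\ol{\CP^2}$. Akbulut~\cite{Akbulut} and Torres~\cite{Torres} found nonorientable manifolds whose smooth structure it changes, while Akbulut and Yasui~\cite{AY} gave a condition under which it has no effect.

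Kasprowski, Powell, and Ray proved that if $S$ and $T$ are concordant, then $M_S$ and $M_T$ are $s$-cobordant, and hence homeomorphic when $\pi_1(M)$ is good~\cite[Theorem~1.1]{KPR}. They asked whether two Gluck twists of an orientable $4$-manifold can be homeomorphic without being diffeomorphic~\cite[Question~1.7]{KPR}, and proposed concordance as one way of obtaining the homeomorphism. We show that this can be done in a closed manifold, and in infinitely many ways.

\begin{theorem}\label{thm:infinite}
There is a closed, orientable, smooth $4$-manifold $M$ with torsion-free fundamental group, together with smoothly embedded $2$-spheres $S_k,T_k\subseteq M$ for $k\geq1$, all with trivial normal bundle, such that the following hold.
\begin{enumerate}[(i)]
\item The sphere $S_k$ is smoothly concordant to $T_k$, and $M_{T_k}$ is diffeomorphic to $M$.
\item Each $M_{S_k}$ is homeomorphic and smoothly $s$-cobordant to $M$.
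\item No two of $M,M_{S_1},M_{S_2},\dots$ are diffeomorphic.
\item For each $k$, the universal covers of $M_{S_k}$ and $M$ are not diffeomorphic.
\end{enumerate}
\end{theorem}

In particular, $M$ has infinitely many smooth structures which all agree after one connected sum with $\CP^2$, and which also all agree after one connected sum with $\ol{\CP^2}$. Our second result shows that there is no uniform bound on the number of smooth structures arising from one concordance class.

\begin{theorem}\label{thm:many}
For every $n\geq2$ there is a closed, orientable, smooth $4$-manifold containing $n$ smoothly concordant $2$-spheres with trivial normal bundle, whose Gluck twists are pairwise homeomorphic and pairwise non-diffeomorphic.
\end{theorem}

Both theorems are proved in Section~\ref{sec:exotic}. They come from the following local model. Let $A$ be the $0$-trace of a slice knot $J$, and let $R:=A\natural(-A)$. The cores of the two $2$-handles can be joined by the product annulus on $J$, giving a sphere $S$. They can also be joined by a concordance from $J$ to the unknot followed by its reverse, giving a sphere $T$.

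\begin{proposition}\label{prop:local}
The spheres $S,T\subseteq R$ are smoothly concordant, and $R_S$ and $R_T$ are homeomorphic relative to the boundary. The group $H_2(R_T)\cong\Z^2$ has a basis represented by disjoint smoothly embedded spheres. For a suitable slice knot $J$, any two disjoint smoothly embedded spheres in $R_S$ have linearly dependent homology classes.
\end{proposition}

\subsection{The method and its sources}

For concordant spheres, the diffeomorphism between the blow-ups of $M_S$ and $M_T$ preserves the exceptional class. We therefore need an invariant that is lost on blowing up. We use the involutive Heegaard Floer maps of spin cobordisms, due to Hendricks, Hom, Stoffregen, and Zemke~\cite{HHSZ}. Kang~\cite{Kang} used these maps to find a cork that survives a stabilisation by $S^2\times S^2$, and our knot $J$ and the one Floer homology computation that we need are his. The difference between twisted and untwisted stabilisation was already used to construct nonorientable exotic Gluck twists in~\cite[Proposition~1.6]{KPR}.

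Kang's obstruction compares two fillings relative to a fixed boundary. We turn it into an obstruction to disjoint spheres, which passes to submanifolds and does not refer to a boundary. We then close up using Davis's reflection trick~\cite{Davis}. Here we follow Davis, Hayden, Huang, Ruberman, and Sunukjian~\cite{DHHRS}, from whom we also take the device of embedding unwanted chambers in $4$-balls. Other recent applications of their method appear in~\cite{Baykur,KLMM}. In our examples the two halves of $R$ lie in different chambers, and the $1$-handle between them runs $k$ times around an $S^1\times S^3$ summand. We recover $k$ from the pattern of obstructed pairs of spheres in the universal cover.

Our spheres are homotopically essential, and our closed manifolds have infinite fundamental group. The proof uses both facts, so it does not address the classical problem for $S^4$. That problem is also separate from the recently announced exotic $4$-spheres (see~\cite{Verjovsky}), which play no role here. We do not know the answer to the following question.

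\begin{question}
Can a Gluck twist change the smooth structure of a closed, simply connected $4$-manifold?
\end{question}

\subsection{Conventions}

Manifolds are smooth and oriented, and embeddings are smooth unless stated otherwise. A \emph{sphere} is an embedded $2$-sphere in the interior of a $4$-manifold. If $L\subseteq X$ is a locally finite union of disjoint spheres with trivial normal bundles, then $X_L$ is the result of twisting along all of them. Singular homology has integer coefficients. When we say that two manifolds are not diffeomorphic, we exclude orientation reversing diffeomorphisms as well.

\subsection*{Outline}

Section~\ref{sec:model} describes the local model. Section~\ref{sec:floer} proves the obstruction to disjoint spheres, and with it Proposition~\ref{prop:local}. In Section~\ref{sec:closed} we build the closed manifolds and distinguish them. Section~\ref{sec:exotic} deduces Theorems~\ref{thm:infinite} and~\ref{thm:many}.

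\section{Concordance and homeomorphism}\label{sec:model}

Gluck twisting preserves the fundamental group~\cite[Lemma~2.1]{KPR}. We begin with two further general facts, the first of which is well known.

\begin{lemma}\label{lem:tube}
Let $\Sigma_1,\Sigma_2\subseteq X$ be disjoint spheres with trivial normal bundle, and let $\Sigma$ be obtained by tubing them together along an arc. Then $X_\Sigma$ and $X_{\Sigma_1\cup\Sigma_2}$ are diffeomorphic relative to the complement of a regular neighbourhood of the two spheres and the arc.
\end{lemma}

\begin{proof}
The neighbourhood is $P\cong\natural^2(S^2\times D^2)$. The three spheres are isotopic in $P$ to spheres in $\partial P\cong\#^2(S^1\times S^2)$ satisfying $[\Sigma]=[\Sigma_1]+[\Sigma_2]$ in $H_2(\partial P;\Z/2)$. A Gluck twist along a sphere pushed in from $\partial P$ amounts to regluing $P$ by the corresponding sphere twist of $\partial P$. The isotopy class of a product of sphere twists in $\#^2(S^1\times S^2)$ depends only on the sum of the mod~$2$ homology classes of the spheres~\cite{Laudenbach,BBP}.
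\end{proof}

\begin{lemma}\label{lem:homology}
Let $X$ be a $4$-manifold, possibly noncompact, whose intersection form vanishes. Let $L\subseteq X$ be a locally finite union of disjoint spheres. Then the inclusions induce isomorphisms
\[H_2(X)\xleftarrow{\ \cong\ }H_2(X\sm\nu L)\xrightarrow{\ \cong\ }H_2(X_L).\]
In particular, the intersection form of $X_L$ vanishes.
\end{lemma}

\begin{proof}
The sequence of the pair $(X,X\sm\nu L)$ reads
\[0\to H_2(X\sm\nu L)\to H_2(X)\to\bigoplus_{\pi_0(L)}\Z\to H_1(X\sm\nu L).\]
The map out of $H_2(X)$ records intersection numbers with the components of $L$, so it is zero. Hence the last map, which sends the generators to the meridians, is injective. The Gluck twist preserves the homology classes of the meridians, so the last map in the sequence for $X_L$ is the same.
\end{proof}

We use Lemma~\ref{lem:homology} to identify $H_2(X_L)$ with $H_2(X)$. The identification is natural for codimension zero submanifolds that contain every component of $\ol\nu L$ that they meet.

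Now let $J\subseteq\Int D^3$ be a smoothly slice knot, and write $Y_n:=S^3_n(J)$. Form the $0$-trace $A$ by attaching a $0$-framed $2$-handle to $D^3\times[0,1]$ along $J\times\{0\}$. We call $D^3\times\{1\}\subseteq\partial A$ the \emph{marked ball}. The double of $A$ along the marked ball is
\[R=A\natural(-A)=\big(D^3\times[0,2]\big)\cup(\text{two $2$-handles}).\]
It is simply connected and its intersection form vanishes. Whenever disjoint copies of $A$ and $-A$ lie in a $4$-manifold, we obtain a copy of $R$ by joining their marked balls with a $1$-handle along an arc.

Choose a concordance $C\subseteq D^3\times[0,1]$ from $J\times\{0\}$ to an unknot, which is a product near its ends, and let $\ol C\subseteq D^3\times[1,2]$ be its reflection. Define spheres in $R$ by
\[S:=\text{core}\cup(J\times[0,2])\cup\text{core},\qquad T:=\text{core}\cup C\cup\ol C\cup\text{core}.\]
Capping off the unknot just below level $1$ gives a sphere $\Sigma\subseteq\Int A$ that generates $H_2(A)$. Let $\ol\Sigma\subseteq-A$ be its reflection. Then $T$ is obtained by tubing $\Sigma$ to $\ol\Sigma$, and it is disjoint from suitable parallel copies of these two spheres.

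\begin{lemma}\label{lem:concordant}
The spheres $S$ and $T$ are concordant in $R$, by a concordance that is a product outside $D^3\times[0,2]$. The manifolds $R_S$ and $R_T$ are smoothly $s$-cobordant and homeomorphic, both relative to the boundary.
\end{lemma}

\begin{proof}
Consider $C\times[0,1]\subseteq D^3\times[0,1]^2$. Over one side of the square it is the product annulus on $J$. Over the union of the other three sides it is a copy of $C\cup\ol C$. After moving the corners of the square, it is a concordance between these annuli relative to their boundary. Extend it by the product on the two cores.

By~\cite[Theorem~1.1]{KPR} and its proof, the concordance gives a smooth $s$-cobordism from $R_S$ to $R_T$ relative to the boundary. This cobordism is simply connected, so it is a topological product~\cite[Theorem~7.1A]{FQ}.
\end{proof}

Let $\wh A$ be $A$ with an external collar attached. Put $Z:=\wh A\#(-\wh A)$, where the summing balls lie in the collars. Join the marked balls of $A$ and $-A$ along any arc whose interior misses $A\sqcup(-A)$ and which crosses the summing $3$-sphere once. This gives a copy of $R$ in $Z$, and hence a sphere $S\subseteq Z$. The inclusion of $R$ induces an isomorphism on $H_2$.

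\begin{lemma}\label{lem:product}
The exterior $Z\sm\nu S$ is the exterior of a circle $\gamma$ in $Y_0\times[0,1]$, with $Y_0\times\{1\}=\partial\wh A$. The two framings of $\gamma$ give the surgeries $Z$ and $Z_S$.
\end{lemma}

\begin{proof}
Let $b$ be the ball removed from $\wh A$, and let $\Delta$ be the half of $S$ lying in $\wh A\sm\Int b$. The union of $b$, half of the $1$-handle, and $A$ is a regular neighbourhood of $b\cup\Delta$, and $\wh A$ differs from this union by a collar. Thus $\wh A\sm\Int b$ is a $2$-handle cobordism from $S^3$ to $Y_0$ with core $\Delta$. Upside down, it is a collar on $Y_0$ together with one $2$-handle whose cocore is $\Delta$.

The same holds for the other half of $Z$. The two $2$-handles together form $\ol\nu S$. What remains is two collars on $Y_0$ glued along the exterior of the dual knot, and this is the exterior of a circle in $Y_0\times[0,1]$. Changing the framing of this circle changes the surgery by the Gluck twist along $S$.
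\end{proof}

\section{Disjoint spheres}\label{sec:floer}

The goal of this section is the following obstruction. The additional spheres $K$ are needed because a Gluck twist lifts to many Gluck twists in a covering space.

\begin{proposition}\label{prop:obstruction}
Let $J$ be the knot of Theorem~\ref{thm:Kang} below, and let $S\subseteq Z$ be as in Lemma~\ref{lem:product}. Let $K\subseteq Z\sm S$ be a finite, possibly empty, union of disjoint spheres, each null-homologous in $Z$. Then any two disjoint spheres in $Z_{S\cup K}$ have linearly dependent homology classes.
\end{proposition}

\subsection{Results from Heegaard Floer theory}

We write $\HF$ for $\HF^-$ with coefficients in $\F[[U]]$; see~\cite[Section~2]{MO} for the completed theory. For torsion spin$^c$ structures the modules are graded and completion loses no information. All cobordisms, and their two ends, are connected. A compact connected $4$-manifold $V$ with nonempty connected boundary is viewed as a cobordism from $S^3$ by removing a ball. If $V$ is simply connected and spin, it has a unique self-conjugate spin$^c$ structure $\s_0$, and we put
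\[c(V):=F_{V,\s_0}(1)\in\HF(\partial V).\]
We use the following facts.

\begin{enumerate}[(F1)]
\item The cobordism maps $F_{W,\s}$ satisfy the composition law, the degree formula, and the blow-up formula of~\cite{OS06}. On homology they do not depend on a choice of path~\cite{ZemGraph}. The conjugation involution $\iota$ satisfies $\iota F_{W,\s}=F_{W,\ol\s}\iota$. We write $F_W:=\sum_\s F_{W,\s}$.

\item For each $n$ there is an exact triangle
\[\HF(S^3)\to\HF(Y_n)\to\HF(Y_{n+1})\to\HF(S^3),\]
whose maps are the maps $F_W$ of the standard $2$-handle cobordisms~\cite{OS04,MO}. The first is the $n$-trace, the second is a $(-1)$-framed handle on a meridian, and the third is the reversed $(n+1)$-trace.

\item For homology spheres $Y$ and $Y'$ there is a bilinear pairing $\HF(Y)\times\HF(Y')\to\HF(Y\#Y')$, written $y*z$, with $\iota(y*z)=\iota y*\iota z$~\cite[Theorem~1.1]{HMZ}. It is natural for cobordisms, so if $\partial V=Y'$ then $y*F_{V,\s}(1)=F_{(Y\times[0,1])\natural V,\s}(y)$~\cite{OS03,ZemDual}.

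\item For a self-conjugate spin$^c$ structure on $Y$, involutive Heegaard Floer homology~\cite{HM} fits into an exact sequence
\[\HF(Y,\s)\xrightarrow{1+\iota}\HF(Y,\s)\xrightarrow{\ q\ }\HFI(Y,\s)\xrightarrow{\ p\ }\HF(Y,\s).\]
A cobordism with a self-conjugate spin$^c$ structure and a framed path between its ends induces a map $F^I$ on $\HFI$, with $pF^I=Fp$ and $F^Iq=qF$. These maps are invariants, and they compose when the spin$^c$ structures on the two pieces glue uniquely. The twice punctured $S^2\times S^2$ induces $Q=qp$. See~\cite{HHSZ}, in particular Theorems~1.3 and~13.1.
\end{enumerate}

For $V$ simply connected and spin, put $c^I(V):=F^I_{V,\s_0}(1)$, where $1\in\HFI(S^3)$ is the generator with $p(1)=1$. The path is unique up to isotopy. Its framing does not matter, since a change of framing acts trivially on $\HFI(S^3)$~\cite[Theorem~1.7]{HHSZ}. By (F4),
\begin{equation}\label{eq:stabilise}
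c^I\big(V\#(S^2\times S^2)\big)=q\big(c(V)\big),
\end{equation}
and this vanishes if and only if $c(V)\in\im(1+\iota)$.

\begin{theorem}[Kang]\label{thm:Kang}
There is a smoothly slice knot $J$ and a $U$-torsion class $\delta\in\HF(S^3_{+1}(J))$ such that $\iota\delta=\delta$ and $\delta\notin\im(1+\iota)$.
\end{theorem}

This is the Floer theoretic content of~\cite[Theorem~1.1]{Kang}. Kang constructs homology balls $B_1$ and $B_2$ by $(+1)$-surgery on two slice discs for one knot $J$. He distinguishes their stabilisations by showing that $\delta:=F_{B_1}(1)+F_{B_2}(1)$ does not lie in $\im(1+\iota)$; see Lemma~4.2 and Sections~4--5 of~\cite{Kang}, and~\cite{GK} for further examples. The class $\delta$ is fixed by $\iota$, by (F1). It is torsion because its two summands are non-torsion elements of the same degree in a module of rank one. We fix such a knot $J$ for the rest of the paper.

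\subsection{Vanishing}

The next lemma is a standard consequence of the adjunction inequality.

\begin{lemma}\label{lem:one-sphere}
Let $(W,\s)$ be a cobordism with $c_1(\s)=0$. Suppose that $W$ contains a sphere $\Sigma_0$ of square zero that pairs nontrivially with some class in $H_2(W)$. Then $F_{W,\s}=0$ on $\HF$.
\end{lemma}

\begin{proof}
Choose a closed connected surface $G$ of positive genus with $G\cdot\Sigma_0=m>0$. After adding tubes to $G$, we may assume that it meets $\Sigma_0$ in exactly $m$ points. Resolve the union of $G$ and $n$ parallel copies of $\Sigma_0$. The result is a connected surface $G_n$ of positive genus with
\[G_n^2+\chi(G_n)=G^2+\chi(G)+2n.\]
For large $n$, its square $e$ and genus $g$ therefore satisfy $e>2g-2\geq0$.

Blow up $e$ points of $G_n$ to obtain $W'$. Extend $\s$ to $\s'$ so that $c_1(\s')$ evaluates to $1$ on each exceptional sphere. Then $F_{W',\s'}=F_{W,\s}$. The proper transform $G'$ has square zero and $|\langle c_1(\s'),G'\rangle|=e$. Cut $W'$ along the connected sum of its incoming end with $\partial\ol\nu G'=S^1\times G'$. By the adjunction inequality~\cite[Theorem~7.1]{OS04}, $\HF$ of this $3$-manifold vanishes in the restriction of $\s'$. The composition law gives
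\[\sum_{j\in\Z}F_{W',\,\s'+j\,PD[G']}=0.\]
Since $e\neq0$, the terms have distinct degrees. Hence each of them is zero.
\end{proof}

\begin{lemma}\label{lem:two-spheres}
Let $V$ be simply connected and spin, with boundary a homology sphere. If $V$ contains disjoint spheres $\Sigma_1$ and $\Sigma_2$ of square zero with linearly independent homology classes, then $c^I(V)=0$.
\end{lemma}

\begin{proof}
The intersection form of $V$ is unimodular, so there is a closed connected surface $G$ with $G\cdot\Sigma_1\neq0$ and $G\cdot\Sigma_2=0$. After adding tubes, $G$ is disjoint from $\Sigma_2$. Let $V_1$ be a regular neighbourhood of $\Sigma_1\cup G$, and let $V_2:=V\sm\Int V_1$. Both $\partial V_1$ and $V_2$ are connected.

The form on $H_2(V_1)\cong\Z^2$ is nondegenerate, so $H_2(\partial V_1)\to H_2(V_1)$ is zero. By duality the coboundary $H^1(\partial V_1)\to H^2(V)$ is zero, and therefore spin$^c$ structures on $V_1$ and $V_2$ glue uniquely.

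Take a class pairing nontrivially with $\Sigma_2$, project it to the rational orthogonal complement of $H_2(V_1)$, and clear denominators. The resulting class comes from $H_2(V_2)$. It still pairs nontrivially with $\Sigma_2$, because $\Sigma_2$ is orthogonal to $H_2(V_1)$. Thus Lemma~\ref{lem:one-sphere} applies to both $V_1$ and $V_2$, with the restrictions of $\s_0$.

Since $pF^I_{V_1,\s_0}(1)=F_{V_1,\s_0}(1)=0$, we have $F^I_{V_1,\s_0}(1)=q(y)$ for some $y$. Then
\[c^I(V)=F^I_{V_2,\s_0}\,q(y)=q\,F_{V_2,\s_0}(y)=0.\qedhere\]
\end{proof}

\subsection{Nonvanishing}

Let $W$ be the composite of the cobordisms $Y_{-1}\to Y_0\to Y_1$ in (F2). It is obtained from $Y_0\times[0,1]$ by attaching one $2$-handle to each end. The handle on $Y_0\times\{1\}$ is attached along a meridian of $J$, so $W$ is simply connected. Seen from $Y_{-1}$, the handles are attached along two parallel $(-1)$-framed meridians, whose linking matrix in $Y_{-1}$ is
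\[\begin{pmatrix}-1&0\\0&-1\end{pmatrix}+\begin{pmatrix}1&1\\1&1\end{pmatrix}=\begin{pmatrix}0&1\\1&0\end{pmatrix}.\]
Hence $W$ is spin. Let $W^\circ$ be the exterior of an arc joining the two ends of $W$. It is simply connected and spin, with boundary $(-Y_{-1})\#Y_1$.

\begin{lemma}\label{lem:nonzero}
The class $c(W^\circ)$ does not lie in $\im(1+\iota)$.
\end{lemma}

\begin{proof}
We first show that $F_W$ restricts to an isomorphism between the $U$-torsion submodules of $\HF(Y_{-1})$ and $\HF(Y_1)$. We have $F_W=fg$, where $f$ and $g$ appear in the exact triangles
\begin{gather*}
\HF(S^3)\xrightarrow{\ i\ }\HF(Y_0)\xrightarrow{\ f\ }\HF(Y_1)\to\HF(S^3),\\
\HF(S^3)\to\HF(Y_{-1})\xrightarrow{\ g\ }\HF(Y_0)\xrightarrow{\ j\ }\HF(S^3).
\end{gather*}
Since $J$ is slice, $A$ embeds in $S^4$. The cobordisms inducing $i$ and $j$ can therefore each be completed to $S^3\times[0,1]$. It follows that $i$ is split injective and $j$ is surjective.

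Write $\HF(Y_0)=\im(i)\oplus H'$. As $\HF(S^3)$ is torsion-free, $H'$ contains all the torsion of $\HF(Y_0)$. The map $f$ is injective on $H'$, and by exactness its image contains all the torsion of $\HF(Y_1)$. So $f$ is an isomorphism on torsion. Similarly $g$ is injective, and its image $\ker j$ contains all the torsion of $\HF(Y_0)$. So $g$ is an isomorphism on torsion as well.

Let $y\in\HF(Y_{-1})$ be the unique torsion class with $F_W(y)=\delta$. Since $F_W$ commutes with $\iota$, uniqueness gives $\iota y=y$. The spin$^c$ structures on $W$ other than $\s_0$ come in conjugate pairs, and
\[F_{W,\s}(y)+F_{W,\ol\s}(y)=(1+\iota)F_{W,\s}(y).\]
Thus $F_{W,\s_0}(y)$ is congruent to $\delta$ modulo $\im(1+\iota)$, and so
\begin{equation}\label{eq:not-image}
F_{W,\s_0}(y)\notin\im(1+\iota).
\end{equation}

Push $W^\circ$ into the interior of $W$ and join it to a collar of $Y_{-1}$ by a $1$-handle. This embeds $(Y_{-1}\times[0,1])\natural W^\circ$ in $W$ by a homology equivalence. The complement is a homology cobordism $H$ from $Y_{-1}\#\partial W^\circ$ to $Y_1$, and (F3) gives $F_{W,\s_0}(y)=F_H(y*c(W^\circ))$. If $c(W^\circ)=(1+\iota)z$, then $\iota y=y$ implies
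\[F_{W,\s_0}(y)=(1+\iota)F_H(y*z),\]
contradicting~\eqref{eq:not-image}.
\end{proof}

\begin{lemma}\label{lem:null}
Let $V$ be simply connected and spin, with connected boundary, and let $\Sigma_0\subseteq V$ be a null-homologous sphere. Then $V_{\Sigma_0}$ is simply connected and spin, and $c(V_{\Sigma_0})=c(V)$.
\end{lemma}

\begin{proof}
There is a diffeomorphism $V_{\Sigma_0}\#\ol{\CP^2}\cong V\#\ol{\CP^2}$ relative to the boundary, which takes the exceptional sphere to its connected sum with $\Sigma_0$. See~\cite[Exercise~5.2.7(b)]{GS} and the proof of~\cite[Lemma~3.1]{KPR}, with orientations reversed. Since $[\Sigma_0]=0$, this diffeomorphism preserves the exceptional class and hence its orthogonal complement. So the simply connected manifold $V_{\Sigma_0}$ has even intersection form and is spin. The diffeomorphism also matches the spin$^c$ structures whose first Chern classes evaluate to $1$ on the exceptional class and to $0$ on its complement. Now apply the blow-up formula.
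\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:obstruction}]
By Lemma~\ref{lem:product} we may regard $K$ as lying in $(Y_0\times[0,1])\sm\nu\gamma\subseteq W$, away from the arc that defines $W^\circ$. By Lemma~\ref{lem:homology}, a push-off of each component of $K$ is null-homologous in $Z\sm\nu(S\cup K)$. Each component therefore remains null-homologous in $W$ after twisting along any of the others. Removing the arc does not change $H_2$. Applying Lemma~\ref{lem:null} to one component at a time, we find that $W^\circ_K$ and $W_K$ are simply connected and spin, and that $c(W^\circ_K)=c(W^\circ)$.

Attach the two $2$-handles of $W$ to $Z_{S\cup K}$ and to $Z_K$, and call the results $B$ and $B'$ respectively. These are the two surgeries on $\gamma\subseteq W_K$. Since $\gamma$ is null-homotopic in $W_K$, one of them is $W_K\#(S^2\times S^2)$, which is spin. However, $B'$ is not spin. Indeed, the $(-1)$-framed meridian in $\partial\wh A$ gives a class of square $-1$ in the union of $Z$ and the handles. This class has zero intersection with every component of $K$, so it is represented by a surface disjoint from $K$, and that surface also lies in $B'$. We conclude that
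\[B\cong W_K\#(S^2\times S^2).\]

Suppose that $Z_{S\cup K}$ contains two disjoint spheres with linearly independent classes. They have square zero by Lemma~\ref{lem:homology}. They remain independent in $B$, because attaching $2$-handles is injective on $H_2$. Remove from $B$ a neighbourhood of an arc that joins the two boundary components and misses both spheres. As $B$ is simply connected, all such arcs are isotopic in $B$, so the result is $W_K^\circ\#(S^2\times S^2)$. Its invariant $c^I$ vanishes by Lemma~\ref{lem:two-spheres}. On the other hand, by~\eqref{eq:stabilise} this invariant equals $q(c(W^\circ))$, which is nonzero by Lemma~\ref{lem:nonzero}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
The first assertion is Lemma~\ref{lem:concordant}. Parallel copies of $\Sigma$ and $\ol\Sigma$ that miss $T$ give the required basis of $H_2(R_T)$. The inclusion $R_S\subseteq Z_S$ induces an isomorphism on $H_2$, so the last assertion follows from Proposition~\ref{prop:obstruction} with $K=\emptyset$.
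\end{proof}

\section{Closed manifolds}\label{sec:closed}

\subsection{The reflection trick}

We recall the construction of~\cite{Davis}, in the form given in~\cite[Section~3]{DHHRS}. Choose a smooth flag triangulation of $\partial\wh A$, with $m$ vertices, and let $\Gamma$ be the associated right-angled Coxeter group. There is a smooth oriented $4$-manifold $\cD$ without boundary on which $\Gamma$ acts smoothly and properly, with fundamental domain $\wh A$. The translates of $\wh A$ are the \emph{chambers}. They can be ordered so that each meets the union of its predecessors in a $3$-ball. The union $P_n$ of the first $n$ chambers is then PL homeomorphic to their boundary connected sum~\cite[Lemmas~3.1 and~3.2]{DHHRS}. The interiors of the $P_n$ exhaust $\cD$.

Each chamber $c$ contains in its interior a copy $A_c$ of $\pm A$, and a copy $\Sigma_c$ of $\Sigma$. Put $e_c:=[\Sigma_c]$. The manifolds $P_n$ and $\cD$ are simply connected, their second homology is freely generated by the classes $e_c$ of their chambers, and their intersection forms vanish. Each $\partial P_n$ is connected.

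The commutator subgroup $\Gamma_0\leq\Gamma$ is torsion-free, and acts freely and preserving orientation. Thus
\[N:=\cD/\Gamma_0\]
is a closed oriented $4$-manifold with fundamental group $\Gamma_0$. The group $\Gamma/\Gamma_0\cong(\Z/2)^m$ acts on $N$ and permutes its $2^m$ chambers simply transitively. Each standard generator reverses the orientation. By subdividing the triangulation, we can make $m$ as large as we like.

The next lemma follows the proof of~\cite[Theorem~4.1]{DHHRS}.

\begin{lemma}\label{lem:embed}
The manifold $\Int P_n$ embeds in $S^4$. For every chamber $c$ of $P_n$, there is also an embedding of $\Int P_n$ in $\pm\wh A$ that is the identity on $A_c$ and sends $e_d$ to zero for all $d\neq c$.
\end{lemma}

\begin{proof}
Both $\wh A$ and $-\wh A$ embed in $S^4$, so any boundary connected sum of copies of them does too. By moving the summing $3$-balls within collars, write $P_n=(\pm\wh A)\natural P'$, where the first summand is the chamber $c$ and $A_c$ has not been moved. Embed $P'$ in $S^4$, and remove a $4$-ball that meets $P'$ exactly in the summing $3$-ball. This gives a PL embedding
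\[P_n\hookrightarrow(\pm\wh A)\natural D^4\cong\pm\wh A\]
with the required properties. In dimension four, a PL homeomorphism of smooth manifolds can be smoothed relative to a closed set near which it is already smooth~\cite{HirschMazur}. So both embeddings can be made smooth on $\Int P_n$.
\end{proof}

\subsection{The twisted manifolds}

Let
\[X:=N\#(S^1\times S^3),\qquad\pi:=\pi_1(X)=\Gamma_0*\Z,\]
where the summing ball $b\subseteq N$ lies in the interior of a chamber and misses every $A_c$. Choose distinct chambers $c_1,c_1',\dots,c_r,c_r'$ of $N$ with $A_{c_i}=A$ and $A_{c_i'}=-A$ as oriented manifolds, and choose positive integers $k_1,\dots,k_r$.

For each $i$, join the marked balls of $A_{c_i}$ and $A_{c_i'}$ by an arc of the following kind. It runs in $N\sm\Int b$ from $A_{c_i}$ to $\partial b$, goes $k_i$ times around the $S^1\times S^3$ summand, crosses $\partial b$ a second time, and runs in $N\sm\Int b$ to $A_{c_i'}$. We take the arcs to be disjoint, with interiors missing all the $A_c$. They determine disjoint copies $R_1,\dots,R_r$ of $R$ in $X$. Denote the two spheres in $R_i$ by $S(R_i)$ and $T(R_i)$.

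For $I\subseteq\{1,\dots,r\}$, let $X(I)$ be the result of twisting $X$ along $S(R_i)$ for $i\in I$ and along $T(R_i)$ for $i\notin I$.

\begin{proposition}\label{prop:invariant}
Among the manifolds obtained from $X$ in this way, for all choices of $r$, chambers, arcs, and $I$, the integer
\[d:=\gcd\{k_i\mid i\in I\}\]
is a diffeomorphism invariant, where $d=0$ if $I=\emptyset$. Moreover, the second homology of the universal cover of $X(I)$ is generated by a family of pairwise disjoint spheres if and only if $I=\emptyset$.
\end{proposition}

We first describe the universal covers. The lifts of $\partial b$, which we call \emph{necks}, cut $\wt X$ into punctured copies of $\cD$ and of $\R\times S^3$, arranged in a tree. Index the copies $\cD_v$ of $\cD$ by $\cV:=\pi/\Gamma_0$. Since $R$, $R_S$, and $R_T$ are simply connected, $X(I)$ has fundamental group $\pi$, and its universal cover $\wt X(I)$ is obtained from $\wt X$ by twisting along all lifts of the chosen spheres. By Lemma~\ref{lem:homology},
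\[H_2(\wt X(I))=H_2(\wt X)=\bigoplus_{v\in\cV}H_v,\qquad H_v:=H_2(\cD_v)=\bigoplus_{c\subseteq\cD_v}\Z e_c.\]

A \emph{bridge} is a lift of some $R_i$ with $i\in I$. It joins a chamber $c$ of some $\cD_v$ to a chamber $c'$ of some $\cD_{v'}$, and $v\neq v'$ because $k_i\neq0$. Each $A_c$ lies in at most one lift of the $R_i$. Call a subset of $\wt X$ \emph{saturated} if it contains every lift of $R_1,\dots,R_r$ that it meets. Every compact set lies in a saturated compact set, and each saturated subset of $\wt X$ has a twisted counterpart in $\wt X(I)$.

\begin{lemma}\label{lem:families}
\leavevmode
\begin{enumerate}[(a)]
\item There is a family of pairwise disjoint spheres in $\wt X(I)$ consisting of one sphere in a class $e_c\pm e_{c'}$ for each bridge, where $c$ and $c'$ are the chambers that it joins, and one sphere in the class $e_c$ for each remaining chamber $c$.
\item Suppose that a bridge joins $c$ to $c'$. For any family of pairwise disjoint spheres in $\wt X(I)$, the projections of their classes to $\Z e_c\oplus\Z e_{c'}$ span a subgroup of rank at most one.
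\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take a parallel copy of $S$ in each bridge. In each remaining chamber take a parallel copy of $\Sigma_c$ that misses the lifts of the $T(R_i)$.

For (b), it suffices to consider two spheres. They lie in the counterpart of a saturated compact codimension zero submanifold $\Omega\subseteq\wt X$, which we may take to contain the given bridge. Let $\cD_v$ and $\cD_{v'}$ contain $c$ and $c'$. The set $\Omega$ lies in a connected sum, along a finite subtree, of copies of $\Int P_n$ and of $\R\times S^3$, for some large $n$. Use Lemma~\ref{lem:embed} to embed the summand from $\cD_v$ in $\wh A$ by the identity on $A_c$, and the summand from $\cD_{v'}$ in $-\wh A$ by the identity on $A_{c'}$. Embed every other summand in $S^4$. Taking the connected sum of these embeddings gives
\[\phi\colon\Omega\hookrightarrow\wh A\#(-\wh A)=Z.\]
On second homology, $\phi$ induces the inclusion into $H_2(\wt X)$ followed by the projection to $\Z e_c\oplus\Z e_{c'}=H_2(Z)$.

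As the summing sphere of $Z$ we may use the neck through which the bridge leaves $\cD_v$. The arc of the bridge crosses this neck exactly once. So $\phi$ takes the twisting sphere of the bridge to a sphere $S\subseteq Z$ as in Lemma~\ref{lem:product}. Let $K$ be the image of the other twisting spheres in $\Omega$. Their classes involve neither $e_c$ nor $e_{c'}$, so each component of $K$ is null-homologous in $Z$. Now $\phi$ induces an embedding of the twisted counterpart of $\Omega$ in $Z_{S\cup K}$, and this embedding induces the same projection on homology. The claim follows from Proposition~\ref{prop:obstruction}.
\end{proof}

A diffeomorphism need not preserve the basis $\{e_c\}$. The next lemma shows that it does preserve the coarser decomposition into the $H_v$.

\begin{lemma}\label{lem:summands}
A class $\alpha\in H_2(\wt X(I))$ lies in one of the subgroups $H_v$ if and only if, for every compact subset of $\wt X(I)$, the class $\alpha$ is carried by a single component of the complement.
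\end{lemma}

\begin{proof}
It is enough to test the counterparts of saturated compact sets $\Omega\subseteq\wt X$. The components of $\wt X\sm\Omega$ are saturated. They correspond to the components of the complement in $\wt X(I)$, and by Lemma~\ref{lem:homology} corresponding components carry the same classes. We may therefore work in $\wt X$.

Let $\alpha\in H_v$. For large $n$, the class $\alpha$ is carried by $P_n\subseteq\cD_v$. As $P_n$ is simply connected with vanishing intersection form, $H_2(\partial P_n)\to H_2(P_n)$ is surjective. So $\alpha$ is carried by $\partial P_n$. This hypersurface is connected, misses the lifts of $b$, and misses $\Omega$ when $n$ is large.

Conversely, suppose that $\alpha$ has nonzero components in $H_v$ and $H_{v'}$, where $v\neq v'$. Choose $\Omega$ to contain a neck separating $\cD_v$ from $\cD_{v'}$. Each component of $\wt X\sm\Omega$ lies on one side of this neck, and so cannot carry $\alpha$.
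\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invariant}]
The last assertion is immediate from Lemma~\ref{lem:families}. For the first, call distinct elements $v,v'\in\cV$ \emph{adjacent} if some bridge joins $\cD_v$ to $\cD_{v'}$. We claim that they are adjacent if and only if the following holds.
\begin{itemize}
\item[($*$)] For every family of pairwise disjoint spheres in $\wt X(I)$, there is a nonzero homomorphism $f\colon H_2(\wt X(I))\to\Z$ that vanishes on these spheres and on $H_u$ for all $u\notin\{v,v'\}$.
\end{itemize}
If $v$ and $v'$ are adjacent, then Lemma~\ref{lem:families}(b) provides such an $f$, factoring through $\Z e_c\oplus\Z e_{c'}$. Conversely, apply ($*$) to the family in Lemma~\ref{lem:families}(a), and choose $c$ with $f(e_c)\neq0$. Then a bridge must join $c$ to some $c'$, and $f(e_{c'})=\pm f(e_c)\neq0$. So both chambers lie in $\cD_v\cup\cD_{v'}$. They lie in different copies of $\cD$, and hence $v$ and $v'$ are adjacent. This proves the claim.

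By Lemma~\ref{lem:summands}, the union of the $H_v$ is determined by the manifold $\wt X(I)$, and the $H_v$ are the maximal subgroups contained in this union. A diffeomorphism between two of our closed manifolds lifts to the universal covers. It therefore induces a bijection of $\cV$ that is equivariant with respect to the induced isomorphism of fundamental groups. By the claim, this bijection and its inverse preserve adjacency.

Let $\Lambda\trianglelefteq\pi$ be generated by those $g$ for which there is some $v\in\cV$ such that $gv$ is equal or adjacent to $v$. We have shown that the isomorphism type of $\pi/\Lambda$ is a diffeomorphism invariant. It remains to compute it. The stabilisers of points of $\cV$ are the conjugates of $\Gamma_0$, and they generate the kernel of the projection $\lambda\colon\Gamma_0*\Z\to\Z$. Since $\pi$ acts transitively on $\cV$, every lift of $R_i$ joins some $\cD_v$ to $\cD_{gv}$ for some $g$, and any such $g$ has $\lambda(g)=\pm k_i$. Thus $\pi/\Lambda\cong\Z/d\Z$, which determines $d$.
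\end{proof}

\section{Exotic manifolds from Gluck twists on concordant spheres}\label{sec:exotic}

To prove the main theorems we combine several twists into one, using Lemma~\ref{lem:tube}. When we tube a sphere $S(R_i)$ or $T(R_i)$ to another sphere, we start the tube on the core of a $2$-handle of $R_i$ and leave $R_i$ along a cocore. The rest of each tube stays outside all the copies of $R$. The same tubes can then be used for $S(R_i)$ and for $T(R_i)$. The concordances of Lemma~\ref{lem:concordant} are products near the tubes, so they extend to concordances of the tubed spheres.

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Choose oppositely oriented chambers $c$ and $c'$ of $N$, and a nontrivial orientation preserving element $\sigma\in\Gamma/\Gamma_0$. The four chambers $c$, $c'$, $\sigma c$, and $\sigma c'$ are distinct. Define
\[M:=X_{\Sigma_{\sigma c}\cup\Sigma_{\sigma c'}}=N_{\Sigma_{\sigma c}\cup\Sigma_{\sigma c'}}\#(S^1\times S^3).\]
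This manifold is closed and oriented, and its fundamental group $\Gamma_0*\Z$ is torsion-free. Let $L\subseteq M$ consist of the core spheres of the two reglued copies of $D^2\times S^2$. Twisting along them undoes the original twists, so $M_L\cong X$.

For $k\geq1$, let $R^{(k)}\subseteq X$ be the copy of $R$ constructed in Section~\ref{sec:closed} with $r=1$, chambers $c$ and $c'$, and $k_1=k$. It misses $A_{\sigma c}$ and $A_{\sigma c'}$, so it also lies in $M\sm L$. Let $S_k$ and $T_k$ be obtained by tubing $S(R^{(k)})$ and $T(R^{(k)})$, respectively, to the two components of $L$. These spheres have trivial normal bundle and are concordant. By Lemma~\ref{lem:tube},
\[M_{S_k}\cong X_{S(R^{(k)})}\qquad\text{and}\qquad M_{T_k}\cong X_{T(R^{(k)})}\cong N_{\Sigma_c\cup\Sigma_{c'}}\#(S^1\times S^3)\cong M,\]
where the last diffeomorphism is induced by $\sigma$. This proves (i).

The manifolds $X_{S(R^{(k)})}$ and $X_{T(R^{(k)})}$ differ by replacing $R_S$ with $R_T$. The homeomorphism and the $s$-cobordism of Lemma~\ref{lem:concordant} extend over the complement by the identity and by a product, respectively. This proves (ii).

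The invariant $d$ of Proposition~\ref{prop:invariant} equals $k$ for $X_{S(R^{(k)})}$ and equals $0$ for $X_{T(R^{(k)})}$. This proves (iii), and the last assertion of that proposition gives (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Put $r:=n-1$, and choose the triangulation so that $N$ has at least $r$ chambers of each orientation. Carry out the construction of Section~\ref{sec:closed} with $k_i:=2^i$. For $1\leq j\leq n$, form a sphere in $X$ by tubing together the spheres $T(R_i)$ with $i<j$ and the spheres $S(R_i)$ with $i\geq j$, using the same tubes for every $j$. These $n$ spheres have trivial normal bundle and are pairwise concordant.

By Lemma~\ref{lem:tube}, the Gluck twist along the $j$th sphere is $X(\{j,\dots,r\})$. These manifolds are pairwise homeomorphic by Lemma~\ref{lem:concordant}. The invariant $d$ equals $2^j$ for $j<n$ and equals $0$ for $j=n$. By Proposition~\ref{prop:invariant}, no two of them are diffeomorphic.
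\end{proof}

\begin{thebibliography}{DHHRS24}

\bibitem[Akb88]{Akbulut} S.~Akbulut, \emph{Constructing a fake $4$-manifold by Gluck construction to a standard $4$-manifold}, Topology \textbf{27} (1988), 239--243.

\bibitem[AY13]{AY} S.~Akbulut and K.~Yasui, \emph{Gluck twisting $4$-manifolds with odd intersection form}, Math. Res. Lett. \textbf{20} (2013), 385--389.

\bibitem[Bay26]{Baykur} R.~\.I.~Baykur, \emph{Exotic smooth structures on nonorientable $4$-manifolds}, arXiv:2611.21967.

\bibitem[BBP23]{BBP} T.~Brendle, N.~Broaddus, and A.~Putman, \emph{The mapping class group of connect sums of $S^2\times S^1$}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem[Dav83]{Davis} M.~W.~Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. \textbf{117} (1983), 293--324.

\bibitem[DHHRS24]{DHHRS} M.~Davis, K.~Hayden, J.~Huang, D.~Ruberman, and N.~Sunukjian, \emph{Exotic aspherical $4$-manifolds}, arXiv:2411.19400.

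\bibitem[FQ90]{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[Glu62]{Gluck} H.~Gluck, \emph{The embedding of two-spheres in the four-sphere}, Trans. Amer. Math. Soc. \textbf{104} (1962), 308--333.

\bibitem[GS99]{GS} R.~E.~Gompf and A.~I.~Stipsicz, \emph{$4$-manifolds and Kirby calculus}, American Mathematical Society, 1999.

\bibitem[GK24]{GK} G.~Guth and S.~Kang, \emph{Invariant splitting principles for the Lipshitz--Ozsv\'ath--Thurston correspondence}, arXiv:2404.06618.

\bibitem[HHSZ22]{HHSZ} K.~Hendricks, J.~Hom, M.~Stoffregen, and I.~Zemke, \emph{Naturality and functoriality in involutive Heegaard Floer homology}, arXiv:2201.12906.

\bibitem[HM17]{HM} K.~Hendricks and C.~Manolescu, \emph{Involutive Heegaard Floer homology}, Duke Math. J. \textbf{166} (2017), 1211--1299.

\bibitem[HMZ18]{HMZ} K.~Hendricks, C.~Manolescu, and I.~Zemke, \emph{A connected sum formula for involutive Heegaard Floer homology}, Selecta Math. \textbf{24} (2018), 1183--1245.

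\bibitem[HM74]{HirschMazur} M.~W.~Hirsch and B.~Mazur, \emph{Smoothings of piecewise linear manifolds}, Ann. of Math. Studies 80, Princeton University Press, 1974.

\bibitem[Kan22]{Kang} S.~Kang, \emph{One stabilization is not enough for contractible $4$-manifolds}, arXiv:2210.07510.

\bibitem[KPR23]{KPR} D.~Kasprowski, M.~Powell, and A.~Ray, \emph{Gluck twists on concordant or homotopic spheres}, Math. Res. Lett. \textbf{30} (2023), 1787--1811.

\bibitem[KLMM26]{KLMM} H.~Konno, J.~Lin, A.~Mukherjee, and J.~Mu\~noz-Ech\'aniz, \emph{Exotic diffeomorphisms on closed aspherical $4$-manifolds}, arXiv:2610.21083.

\bibitem[Lau74]{Laudenbach} F.~Laudenbach, \emph{Topologie de la dimension trois: homotopie et isotopie}, Ast\'erisque \textbf{12} (1974).

\bibitem[MO10]{MO} C.~Manolescu and P.~Ozsv\'ath, \emph{Heegaard Floer homology and integer surgeries on links}, arXiv:1011.1317.

\bibitem[OS03]{OS03} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. \textbf{173} (2003), 179--261.

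\bibitem[OS04]{OS04} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. \textbf{159} (2004), 1159--1245.

\bibitem[OS06]{OS06} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic triangles and invariants for smooth four-manifolds}, Adv. Math. \textbf{202} (2006), 326--400.

\bibitem[Tor17]{Torres} R.~Torres, \emph{Smooth structures on nonorientable four-manifolds and free involutions}, J. Knot Theory Ramifications \textbf{26} (2017).

\bibitem[Ver26]{Verjovsky} A.~Verjovsky, \emph{Conditional consequences of the proposed exotic four-spheres for four-manifolds and solenoids}, arXiv:2612.09805.

\bibitem[Zem15]{ZemGraph} I.~Zemke, \emph{Graph cobordisms and Heegaard Floer homology}, arXiv:1512.01184.

\bibitem[Zem21]{ZemDual} I.~Zemke, \emph{Duality and mapping tori in Heegaard Floer homology}, J. Topol. \textbf{14} (2021).

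\end{thebibliography}
\end{document}
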